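# Ideals, stable rank and pure infiniteness of arbitrary reduced free product C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ideals of the reduced free product of two unital C\*-algebras are determined for all states with faithful GNS representations, unless both GNS spaces are two-dimensional. A necessary and sufficient condition for simplicity is obtained in all cases. Every tracial reduced free product is shown to have stable rank 1, and every simple nontracial one to be purely infinite. Simplicity is shown to be equivalent to selflessness.

## Introduction.

Let $A_1$ and $A_2$ be unital C\*-algebras, neither equal to $\mathbb C$, with states $\phi_1$ and $\phi_2$ whose GNS representations are faithful. This paper concerns the structure of their reduced free product
$$(\mathfrak A,\phi)=(A_1,\phi_1)*(A_2,\phi_2),\tag{1}$$
as defined by Voiculescu [V] and Avitzour [Av].

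The early results depend on a supply of unitaries. Extending work of Powers [Po], Avitzour proved simplicity when the factors contain enough orthogonal unitaries. Under his hypothesis, Dykema, Haagerup and Rørdam [DHR] proved stable rank 1 for traces.

Dykema [D2] then treated finite dimensional abelian factors. He found all the ideals, proved stable rank 1, and showed that $\mathfrak A$ is simple exactly when $\phi_1(p)+\phi_2(q)<1$ for all minimal projections $p$ and $q$. He also proved simplicity when the centralizer of one state contains a Haar unitary. He conjectured criteria for simplicity for arbitrary abelian factors and for arbitrary finite dimensional factors. He further conjectured that the stable rank is 1 for all faithful traces. Ivanov [I] found the criterion for finite dimensional factors with traces, and Thiel [T] showed that every diffuse trace admits a Haar unitary.

For nontracial states, pure infiniteness was proved in special cases in [DR1], [D3] and [CD]. Choda and Dykema conjectured that it holds whenever $\mathfrak A$ is simple (see [G, Conjecture 4]).

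Recent work has centered on Robert's notion of selflessness [R1]. The free product (1) is known to be selfless in the following situations:

- under rapid decay hypotheses [HKR];
- under Avitzour's condition [FKOP];
- when one factor is selfless [R1], [G];
- when the centralizer of one state contains a Haar unitary [KP].

Kunnawalkam Elayavalli [KE] asks whether every simple reduced free product is selfless. He reports that Gould, Hartglass and Robert settle the case of finite dimensional factors in forthcoming work. I have not seen that work, and it may overlap with the finite dimensional case of the results below.

Here we prove the four conjectures above and answer this question affirmatively, with no further hypothesis on the algebras or the states. To each irreducible representation of a factor we attach a weight, and these weights determine the ideals of $\mathfrak A$. For faithful states, $\mathfrak A$ has a simple ideal of finite codimension. The weights are the numbers that govern free products of von Neumann algebras in the work of Dykema [D1] and Ueda [U].

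The method is to extend a representation of $\mathfrak A$ to a completely positive map, and to examine the images of two projections on the free product Hilbert space. If either image is not invertible, the kernel of the representation consists of compact operators. If both are invertible, the image of the representation is finite dimensional.

Several ingredients have antecedents. The two projections come from the Powers–Avitzour argument and were studied systematically by Hasegawa [H]. Klisse [K] related growth of words to characters and simplicity for Hecke C\*-algebras. Right creation operators are used as in Ozawa's paper [O1], and the damping in Lemma 4.2 is in the spirit of [CHH]. The idea of approximating $\ell+\ell^*$, for a creation operator $\ell$, by elements of the algebra is Ozawa's [O2]. The passage from free elements to comparison and stable rank follows the pattern of [DR2], [DHR] and [R1].

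The results are stated in §1, and §2 contains notation and two lemmas. In §3 we find the smallest ideal that contains a noncompact operator, and in §4 we compute its quotient. In §5 we find the compact operators in $\mathfrak A$. Pure infiniteness is proved in §6, and the tracial case is treated in §7. In §8 we prove the criterion for simplicity and return to the conjectures.

## §1. Statement of the main results.

We let $A_\iota$ act on its GNS space $H_\iota$, with cyclic vector $\xi_\iota$, and we let $\mathfrak A$ act on the GNS space $\mathcal F$ of $\phi$. Ideals are closed and two-sided. Equivalent irreducible representations are identified.

Let $\sigma$ be an irreducible representation of $A_\iota$ on $K_\sigma$. Let $z_\sigma$, possibly zero, be the projection of $H_\iota$ onto the closed span of the subrepresentations equivalent to $\sigma$. There is a unique positive trace class operator $D_\sigma$ on $K_\sigma$ with
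$$\langle az_\sigma\xi_\iota,\xi_\iota\rangle=\operatorname{Tr}(D_\sigma\sigma(a))\qquad(a\in A_\iota).$$
If $D_\sigma$ has finite rank $d\ge1$, with nonzero eigenvalues $t_1,\dots,t_d$, the *weight* of $\sigma$ is
$$\operatorname{wt}(\sigma)=\Big(\frac1{t_1}+\dots+\frac1{t_d}\Big)^{-1}.$$
Otherwise the weight is $0$.

We call $\sigma$ an *atom* if $K_\sigma$ is finite dimensional and $D_\sigma$ is invertible. We call $\sigma$ *isolated* if it does not vanish on $A_\iota\cap\mathcal K(H_\iota)$. For $C(X)$ with a measure, these are the atoms of the measure and the isolated points of $X$, and the weight of a point is its mass. With $\sigma_\iota$ ranging over the irreducible representations of $A_\iota$, let
$$\begin{aligned}
L&=\{(\sigma_1,\sigma_2)\mid\text{both are atoms and }\operatorname{wt}(\sigma_1)+\operatorname{wt}(\sigma_2)\ge1\},\\
L_+&=\{(\sigma_1,\sigma_2)\mid\text{both are isolated and }\operatorname{wt}(\sigma_1)+\operatorname{wt}(\sigma_2)>1\}.
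\end{aligned}$$

Recall that $(\mathfrak A,\phi)$ is *selfless* if, for some $(C,\psi)$ with $C\neq\mathbb C$ and faithful GNS representation, the diagonal embedding of $\mathfrak A$ into some ultrapower extends to a state preserving embedding of $(\mathfrak A,\phi)*(C,\psi)$.

**Theorem 1.** *For the reduced free product* (1), *the following are equivalent:*

1. *$\mathfrak A$ is simple;*
2. *$L$ and $L_+$ are empty;*
3. *$(\mathfrak A,\phi)$ is selfless.*

*If $\phi_1$ and $\phi_2$ are faithful, the second condition says that $\operatorname{wt}(\sigma_1)+\operatorname{wt}(\sigma_2)<1$ for all atoms $\sigma_1,\sigma_2$.*

**Theorem 2.** *Suppose $H_1$ and $H_2$ are not both two-dimensional, and let $\mathfrak K=\mathfrak A\cap\mathcal K(\mathcal F)$. There is an ideal $\mathfrak J\not\subseteq\mathfrak K$ with the following properties.*

*(i) Every ideal of $\mathfrak A$ is contained in $\mathfrak K$ or contains $\mathfrak J$. In particular, $\mathfrak J/(\mathfrak J\cap\mathfrak K)$ is simple.*

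*(ii) The set $L$ is finite. Each of its pairs defines a representation $\sigma_1\otimes\sigma_2$ of $\mathfrak A$, and these representations induce an isomorphism*
$$\mathfrak A/\mathfrak J\cong\bigoplus_{(\sigma_1,\sigma_2)\in L}B(K_{\sigma_1}\otimes K_{\sigma_2}).$$

*(iii) $\mathfrak K$ is a direct sum of elementary C\*-algebras, one for each element of $L_+$.*

*(iv) If $\phi_1$ and $\phi_2$ are faithful, then $L_+\subseteq L$, the ideal $\mathfrak J$ is simple, and*
$$\mathfrak A=\mathfrak A_0\oplus\bigoplus_{(\sigma_1,\sigma_2)\in L_+}B(K_{\sigma_1}\otimes K_{\sigma_2}),\qquad\mathfrak J\subseteq\mathfrak A_0.$$
*Moreover, $\mathfrak J$ is unital if and only if $L=L_+$.*

Here $\sigma_1\otimes\sigma_2$ sends $a_1\in A_1$ to $\sigma_1(a_1)\otimes1$ and $a_2\in A_2$ to $1\otimes\sigma_2(a_2)$. The restriction on dimensions is necessary, because $\mathbb C^2*\mathbb C^2$ has a continuum of two-dimensional irreducible representations.

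**Theorem 3.** *Keep the hypothesis and notation of Theorem 2.*

*(i) If $\phi_1$ and $\phi_2$ are not both traces, then $\mathfrak J/(\mathfrak J\cap\mathfrak K)$ is purely infinite.*

*(ii) If both are traces, then $\mathfrak J$ has a unique tracial state and has strict comparison with respect to it, and $\mathfrak A$ has stable rank 1.*

For finite dimensional abelian factors, $L\setminus L_+$ and $\mathfrak J$ are the set $L_0$ and the ideal $\mathfrak A_{00}$ of [D2, Theorem 1].

## §2. Preliminaries.

Write $\bar\iota$ for the index other than $\iota$, and put $N_\iota=A_\iota''$. The vector state of $\xi_\iota$ on $B(H_\iota)$ is again denoted $\phi_\iota$. For $X\subseteq B(H_\iota)$ put $X^\circ=X\cap\ker\phi_\iota$, and put $H_\iota^\circ=H_\iota\ominus\mathbb C\xi_\iota$. Then
$$\mathcal F=\mathbb C\Omega\oplus\bigoplus_{n\ge1}\ \bigoplus_{\iota_1\ne\iota_2\ne\dots\ne\iota_n}H^\circ_{\iota_1}\otimes\dots\otimes H^\circ_{\iota_n}.$$
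A *tensor* means an elementary tensor in one of these summands. It has length $n$, begins with $\iota_1$ and ends with $\iota_n$. The same language is used for *reduced words* $w=a_1\cdots a_n$, where $a_j\in A_{\iota_j}^\circ$, and we write $\hat w=w\Omega$.

Let $P_\iota$ project onto the span of the tensors beginning with $\iota$, and let $Q_\iota=1-P_\iota$. Thus $P_\iota\le Q_{\bar\iota}$. Let $1-R_\iota$ project onto the span of the tensors ending with $\iota$. Let $\Pi_n$ project onto the span of the tensors of length at least $n$, with $\Pi_0=1$. There are the usual identifications
$$\mathcal F=H_\iota\otimes Q_\iota\mathcal F=R_\iota\mathcal F\otimes H_\iota.$$
An operator $a\in B(H_\iota)$ acts on $\mathcal F$ as $a\otimes1$ in the first picture, and this action is still written $a$. It acts as $\rho_\iota(a)=1\otimes a$ in the second picture. The following facts are immediate from the definitions.

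(a) If the reduced word $w$ ends with $\iota$ and $\eta\in Q_\iota\mathcal F$, then $w\eta=\hat w\otimes\eta$.

(b) Let $w$ be a reduced word of length at most $N$, and let $\beta$ be a tensor of length greater than $N$. Then $w(\beta\otimes\eta)=w\beta\otimes\eta$. Moreover, $w\beta$ is a sum of tensors that end with the same index as $\beta$ and whose lengths are within $N$ of that of $\beta$.

(c) An operator $a\in B(H_\iota)$ commutes with $\rho_{\bar\iota}(B(H_{\bar\iota}))$. The commutator $[a,\rho_\iota(y)]$ equals $[a,y]$ on $H_\iota=\mathbb C\Omega\oplus H_\iota^\circ$ and vanishes on the orthogonal complement. In particular, if $y$ has finite rank, then $\rho_\iota(y)$ commutes with $\mathfrak A$ modulo compact operators.

Let $\theta_\eta=\langle\,\cdot\,,\eta\rangle\eta$. A finite family $E$ in $B(H_\iota)^\circ$ is a *Bessel family* if $\sum_{c\in E}\theta_{c^*\xi_\iota}\le1$. Since $c^*Q_\iota\Pi_nc=\theta_{c^*\xi_\iota}\otimes\Pi_n$, every Bessel family satisfies
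$$\sum_{c\in E}c^*Q_\iota\Pi_nc\le Q_{\bar\iota}\Pi_{n+1}.\tag{2}$$
The same inequality holds with $\rho_\iota(c)$ in place of $c$ and $R$ in place of $Q$.

For a projection $p\in B(H_\iota)$ with $0<\phi_\iota(p)<1$, put
$$u_p=\frac{p-\phi_\iota(p)}{\sqrt{\phi_\iota(p)(1-\phi_\iota(p))}}.$$
Then $\{u_p\}$ is a Bessel family. The two eigenvalues of $u_p$ have product $-1$, so $u_p[p,y]u_p=-[p,y]$ for any $y$. Hence, whenever two such projections are represented on a common Hilbert space,
$$[p,q]=(u_qu_p)^n\,[p,q]\,(u_pu_q)^n\qquad(n\ge1).\tag{3}$$

**Lemma 2.1.** *Let $B\subseteq B(H_\iota)$ be a unital $*$-subalgebra with a central projection $z$ such that $zB\cong M_d(\mathbb C)$. Let $\sigma:B\to M_d(\mathbb C)$ be the resulting representation. Suppose $\phi_\iota(zb)=\operatorname{Tr}(D\sigma(b))$ with $D$ invertible, and put $\alpha=1/\operatorname{Tr}(D^{-1})$. Then $\alpha\le\phi_\iota(z)/d^2$, and the following hold.*

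*(i) There is a basis $(b_{jk})$ of $zB$ such that the vectors $b_{jk}^*\xi_\iota$ are orthonormal and $\sum b_{jk}^*b_{jk}=\alpha^{-1}z$.*

*(ii) Every Bessel family $E$ in $B^\circ$ satisfies $\sum_{c\in E}\sigma(c)^*\sigma(c)\le(\alpha^{-1}-1)1$, and equality holds for some $E$.*

*Proof.* The bound on $\alpha$ is the inequality $\operatorname{Tr}(D)\operatorname{Tr}(D^{-1})\ge d^2$. For (i), take matrix units $f_{jk}$ diagonalizing $D$, with eigenvalues $t_j$, and put $b_{jk}=t_j^{-1/2}f_{jk}$.

For (ii), fix a unit vector $\eta\in\mathbb C^d$ and an orthonormal basis $(\delta_l)$. Define $\zeta_l\in zB\xi_\iota$ by $\langle\zeta_l,b^*\xi_\iota\rangle=\langle\sigma(b)\eta,\delta_l\rangle$ for $b\in B$. By (i), $\sum_l\|\zeta_l\|^2=\alpha^{-1}$. Taking $b=1$ gives $\sum_l|\langle\zeta_l,\xi_\iota\rangle|^2=1$. Thus
$$\sum_{c\in E}\|\sigma(c)\eta\|^2=\sum_l\sum_{c\in E}|\langle\zeta_l,c^*\xi_\iota\rangle|^2\le\alpha^{-1}-1.$$
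Equality holds when the vectors $c^*\xi_\iota$ form an orthonormal basis of $(zB+\mathbb C1)\xi_\iota\ominus\mathbb C\xi_\iota$. ∎

We will use that, for positive numbers $\alpha_1$ and $\alpha_2$,
$$(\alpha_1^{-1}-1)(\alpha_2^{-1}-1)\le1\iff\alpha_1+\alpha_2\ge1,\tag{4}$$
and likewise with strict inequalities.

From now until the end of §7 we assume, by symmetry, that $\dim H_2\ge3$. Lemmas 2.1 and 4.2 and Proposition 5.1 do not use this assumption.

Fix $e=e^*\in A_1^\circ$ with $\|e\xi_1\|=1$. Fix $f,g\in A_2^\circ$ with $f\xi_2$ and $g\xi_2$ orthonormal. If $\phi_2$ is a trace, take $f$ and $g$ self-adjoint and put $E_0=\{f,g\}$. Otherwise put $E_0=\{c\}$, where $c\in A_2^\circ$ satisfies $\|c^*\xi_2\|=1<\|c\xi_2\|$. Such a $c$ exists: $\phi_2(c^*c-cc^*)$ is positive for some $c$ and is unchanged by centering, and we may then perturb and rescale.

In both cases $E_0$ is a Bessel family, and
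$$\lambda=\sum_{c\in E_0}\|c\xi_2\|^2>1.$$
Let $W_n$ be the set of reduced words $ec_1ec_2\cdots ec_n$ with $c_j\in E_0$. The vectors $\widehat{w^*}$, for $w\in W_n$, are orthonormal. Define $\Phi(y)=\sum_{w\in W_1}w^*yw$, so that $\Phi^n(y)=\sum_{w\in W_n}w^*yw$. By (2) and (a),
$$\Phi^n(Q_1)\le Q_1,\qquad Q_2\Phi^n(1)Q_2=\lambda^nQ_2.\tag{5}$$

**Lemma 2.2.** *The elements $h_n=\lambda^{-n}\Phi^n(1)$ converge in norm to a noncompact positive element $h\in\mathfrak A$. Also $\lambda^{-n}\Phi^n(P_1)\to h$.*

*Proof.* Put $y=h_1-1$. Since $P_1\le Q_2$, (5) gives $P_1yP_1=0$, so $y=Q_1y+P_1yQ_1$. By the Cauchy–Schwarz inequality and (5),
$$\|h_{n+1}-h_n\|=\lambda^{-n}\|\Phi^n(y)\|\le2\|y\|\lambda^{-n/2}\|h_n\|^{1/2}\le\|y\|\lambda^{-n/2}(1+\|h_n\|).$$
Thus $(h_n)$ is bounded, and hence Cauchy. By (5), $Q_2hQ_2=Q_2$, so $h$ is not compact. The last assertion also follows from (5). ∎

We define $\mathfrak J$ to be the ideal of $\mathfrak A$ generated by $h$.

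## §3. The smallest ideal containing a noncompact operator.

**Lemma 3.1.** *Let $a\in\mathfrak A$ be positive and not compact, and let $\iota\in\{1,2\}$. Then there is $x\in\mathfrak A$ with $Q_\iota x^*axQ_\iota\ge Q_\iota$.*

*Proof.* Since $R_1+R_2=1+\theta_\Omega$, the operator $a^{1/2}R_\kappa$ is noncompact for some $\kappa$. After rescaling $a$, there is a weakly null sequence of unit vectors $\zeta_n\in R_\kappa\mathcal F$ with $\langle a\zeta_n,\zeta_n\rangle\ge4$. Choose a self-adjoint $b$ with $\|a-b\|<1$ in the span of $1$ and the reduced words of length at most $N$.

Let $t$ be a unit tensor of length greater than $N$ that begins with $\kappa$ and ends with $2$. The partial isometry $\zeta\mapsto R_\kappa\zeta\otimes t$ is a product of operators $\rho_j(y)$ with $y$ of rank one. By (c),
$$\langle a(\zeta_n\otimes t),\zeta_n\otimes t\rangle-\langle a\zeta_n,\zeta_n\rangle\to0.$$
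After an approximation we therefore have a unit vector $\zeta=y\Omega$ with $\langle a\zeta,\zeta\rangle>3$. Here $y$ is a linear combination of reduced words that end with $2$ and have lengths in $(N,M]$, for some $M$.

Put $m=(ef)^Meg$ if $\iota=2$, and $m=(ef)^Mege$ if $\iota=1$. Let $x=ym$. For $\eta\in Q_\iota\mathcal F$, (a) and (b) give
$$x\eta=\zeta\otimes\hat m\otimes\eta,\qquad bx\eta=b\zeta\otimes\hat m\otimes\eta.$$
Let $\beta$ and $\beta'$ be tensors ending with $2$, of different lengths at most $2M$. Then $\beta\otimes\hat m\otimes\eta$ is orthogonal to $\beta'\otimes\hat m\otimes\eta$. Indeed, if the difference of the lengths is odd, the two vectors begin with different indices. If it is even, the letter $g$ following the shorter tensor meets a letter $f$ following the longer one.

It follows that $\|x\eta\|=\|\eta\|$ and $\langle bx\eta,x\eta\rangle=\langle b\zeta,\zeta\rangle\|\eta\|^2\ge2\|\eta\|^2$. Hence $\langle ax\eta,x\eta\rangle\ge\|\eta\|^2$. ∎

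**Proposition 3.2.** *Let $\pi$ be a unital representation of $\mathfrak A$ on $K$ whose kernel is not contained in $\mathfrak K$. Then there are invertible positive contractions $x_1,x_2\in B(K)$ such that*
$$\sum_{c\in E}\pi(c)^*x_\iota\pi(c)\le x_{\bar\iota}\tag{6}$$
*for every Bessel family $E$ in $A_\iota^\circ$. Moreover, $\pi(h)=0$.*

*Proof.* By Arveson's theorem, $\pi$ extends to a unital completely positive map $\Psi:B(\mathcal F)\to B(K)$. The algebra $\mathfrak A$ lies in its multiplicative domain. Put $x_\iota=\Psi(Q_\iota)$. Then (6) follows from (2).

Suppose $x_\iota$ is not invertible. Composing $\Psi$ with a state that annihilates $x_\iota$ gives a state $\psi$ on $B(\mathcal F)$ that vanishes on $\ker\pi$ and on $Q_\iota$. Then $\psi(Q_{\bar\iota})=1$, so $\psi=\psi(Q_{\bar\iota}\,\cdot\,Q_{\bar\iota})$. Apply Lemma 3.1 to a noncompact positive $a\in\ker\pi$. We get $0=\psi(x^*ax)\ge1$, a contradiction.

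Finally, if $x_1\ge\delta>0$, then iterating (6) gives $\delta\,\pi(\Phi^n(1))\le x_1$. Therefore $\pi(h_n)\to0$. ∎

Applying this to a faithful representation of a quotient of $\mathfrak A$ proves Theorem 2(i).

## §4. The finite dimensional quotient.

**Lemma 4.1.** *Every irreducible representation $\pi$ of $\mathfrak A$ with $\pi(h)=0$ has the form $\sigma_1\otimes\sigma_2$ with $(\sigma_1,\sigma_2)\in L$.*

*Proof.* Take $x_\iota\ge\delta>0$ from Proposition 3.2. Applied to single elements, (6) gives $\delta\|\pi(c)\|^2\le\|c^*\xi_\iota\|^2$ for $c\in A_\iota^\circ$. Taking adjoints and adding scalars, we get a constant $C$ with
$$\|\pi(a)\|\le C\|a\xi_\iota\|\qquad(a\in A_\iota).\tag{7}$$
By Kaplansky's density theorem, $\pi|_{A_\iota}$ extends to a normal representation of $N_\iota$. We still call it $\pi$. By approximation, (6) and (7) remain true on $N_\iota$.

Let $z_\iota\in N_\iota$ be the central support of this representation. By (7), $\phi_\iota$ is faithful on $z_\iota N_\iota$, and $z_\iota N_\iota$ contains no infinite orthogonal family of nonzero projections. So $z_\iota N_\iota$ is finite dimensional, and $\pi|_{A_\iota}$ is a direct sum of atoms.

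We claim that $\pi(p)$ and $\pi(q)$ commute for all projections $p\in N_1$ and $q\in N_2$. We may assume that $q\le z_2$ and that neither image is scalar. Then $u_p$ and $u_q$ are defined, by (7).

We first find $q_0\in\{q,1-q\}$, $c\in(N_2q_0)^\circ$ and $\epsilon>0$ with $\pi(c^*c)\ge\epsilon\pi(q_0)$.

*Case I: $z_2\ne1$.* Then $\phi_2(1-z_2)>0$, because $\xi_2$ is cyclic. Take $q_0=1-q$ and
$$c=\phi_2(1-z_2)(z_2-q)-\phi_2(z_2-q)(1-z_2).$$

*Case II: $z_2=1$.* Then $\phi_2$ is faithful on $N_2$ and $\dim N_2\ge3$. Choose $q_0$ with $\dim N_2q_0\ge2$. If $q_0$ is minimal, any nonzero $c\in(N_2q_0)^\circ$ will do. Otherwise write $q_0=q_1+q_2$ with nonzero projections $q_j$, and take $c=\phi_2(q_2)q_1-\phi_2(q_1)q_2$.

Since $u_qq_0$ is a multiple of $q_0$, we have $c^*\xi_2\perp u_q\xi_2$. So, after rescaling $c$, the pair $\{u_q,c\}$ is a Bessel family. Suppressing $\pi$, (6) gives
$$u_px_1u_p\le x_2,\qquad u_qx_2u_q+c^*x_2c\le x_1.$$
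For $\eta\in K$ put $\eta_n=(u_pu_q)^n\eta$. Then
$$\langle x_1\eta_{n+1},\eta_{n+1}\rangle+\delta\|c\eta_n\|^2\le\langle x_1\eta_n,\eta_n\rangle.$$
Hence $(\eta_n)$ is bounded and $c\eta_n\to0$, so $q_0\eta_n\to0$. The commutator $y=[p,q]$ satisfies $y=q_0y+yq_0$. By (3), $\langle y\eta,\eta\rangle=\langle y\eta_n,\eta_n\rangle\to0$. This proves the claim.

By irreducibility, $\pi=\sigma_1\otimes\sigma_2$ with both $\sigma_\iota$ atoms. Put $\gamma_\iota=\operatorname{wt}(\sigma_\iota)^{-1}-1$. Iterating (6) with the extremal families of Lemma 2.1(ii) gives $\delta(\gamma_1\gamma_2)^n\le1$ for all $n$. By (4), $(\sigma_1,\sigma_2)\in L$. ∎

The next lemma gives the converse. Its second part is needed in §5.

**Lemma 4.2.** *Let $B_\iota\subseteq A_\iota$ be unital $*$-subalgebras with finite dimensional irreducible $*$-representations $\sigma_\iota$. Suppose $\sum_{c\in E}\sigma_\iota(c)^*\sigma_\iota(c)\le\gamma_\iota$ for all Bessel families $E$ in $B_\iota^\circ$. Let $\mathcal B$ be the algebraic unital free product of $B_1$ and $B_2$. It acts on $\mathcal F$, and it acts on $K=K_{\sigma_1}\otimes K_{\sigma_2}$ by $\pi=\sigma_1\otimes\sigma_2$. Fix a unit vector $\eta_0\in K$.*

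*(i) If $\gamma_1\gamma_2\le1$, then $\|\pi(a)\|\le\|a\|_{B(\mathcal F)}$ for all $a\in\mathcal B$.*

*(ii) If $\gamma_1\gamma_2<1$, there is a nonzero intertwiner $V:K\to\overline{\mathcal B\Omega}$ with $\langle V\eta,a\Omega\rangle=\langle\eta,\pi(a)\eta_0\rangle$ for all $a\in\mathcal B$.*

*Proof.* The hypothesis implies that $\sigma_\iota(b)=0$ whenever $b\xi_\iota=0$. Let $w=b_1\cdots b_n$, where each $b_j$ runs through a finite subset of $B^\circ_{\iota_j}$ that gives orthonormal vectors $b_j\xi_{\iota_j}$. Then
$$\sum_w|\langle\eta,\pi(w)\eta_0\rangle|^2\le\sum_w\|\pi(w^*)\eta\|^2\le\gamma_{\iota_1}\cdots\gamma_{\iota_n}\|\eta\|^2.$$
So there is a linear map $v_n$ from $K$ to the length $n$ part of $\overline{\mathcal B\Omega}$ with $\langle v_n\eta,\hat w\rangle=\langle\eta,\pi(w)\eta_0\rangle$ for all reduced words $w\in\mathcal B$ of length $n$. It satisfies $\|v_n\|^2\le C(\gamma_1\gamma_2)^{\lfloor n/2\rfloor}$. We put $v_0\eta=\langle\eta,\eta_0\rangle\Omega$ and $v_{-1}=0$.

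Write the action of $b\in B_\iota$ on $\mathcal F$ as $b_++b_0+b_-$, where the three terms change length by $1$, $0$ and $-1$. Taking inner products with the vectors $\hat w$ shows that
$$v_n\pi(b)=b_+v_{n-1}+b_0v_n+b_-v_{n+1}.$$
So $V_t=\sum_nt^nv_n$, which is nonzero, satisfies
$$V_t\pi(b)=(tb_++b_0+t^{-1}b_-)V_t\qquad(0<t<1).$$
In case (ii) the series also converges at $t=1$, and we take $V=V_1$.

In case (i) put $U_t=V_t/\|V_t\|$. Then $\|aU_t-U_t\pi(a)\|\to0$ as $t\to1$, for every $a\in\mathcal B$. Every limit point of $U_t^*U_t$ has norm one and commutes with the irreducible representation $\pi$. Hence $U_t^*U_t\to1$, and (i) follows. ∎

*Proof of Theorem 2(ii).* Let $(\sigma_1,\sigma_2)\in L$. By Lemma 2.1, (4) and Lemma 4.2(i), $\pi=\sigma_1\otimes\sigma_2$ is a representation of $\mathfrak A$. Lemma 2.1(ii) also gives $\pi(\Phi^n(1))\le1$, so $\pi(h)=0$. Together with Lemma 4.1, this identifies the irreducible representations of $\mathfrak A/\mathfrak J$ with $L$.

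It remains to see that $L$ is finite. The weights of the atoms of $A_\iota$ have sum at most $1$. Each is less than $1$, since $A_\iota\ne\mathbb C$. Every pair in $L$ contains an atom $\sigma$ of weight at least $1/2$, and there are at most four such atoms. Its partner has weight at least $1-\operatorname{wt}(\sigma)>0$, which leaves finitely many choices. ∎

## §5. Compact operators.

Suppose $\operatorname{wt}(\sigma)>0$. Then $z_\sigma H_\iota=K_\sigma\otimes K'_\sigma$, and the commutant $N_\iota'$ acts on $K'_\sigma$ by an irreducible representation $\sigma'$. Since $\xi_\iota$ is cyclic, the Schmidt decomposition of $z_\sigma\xi_\iota$ shows that $\dim K'_\sigma=\operatorname{rank}D_\sigma$. It also shows that Lemma 2.1 applies to $\sigma'$, with $\alpha=\operatorname{wt}(\sigma)$. Every finite dimensional normal irreducible representation of $N'_\iota$ arises in this way.

We use two known results. The first is Voiculescu's commutation theorem [VDN, 1.6.5], which says that $\mathfrak A'$ is generated by $\rho_1(N_1')$ and $\rho_2(N_2')$. The second is Glimm's lemma [Di, 11.2.1]: a state of $A_\iota$ that vanishes on $A_\iota\cap\mathcal K(H_\iota)$ is the limit of the vector states of a weakly null net of unit vectors.

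Like any C\*-algebra of compact operators, $\mathfrak K$ is the direct sum of its minimal ideals, and these are elementary. So the following proposition proves Theorem 2(iii).

**Proposition 5.1.** *The minimal ideals of $\mathfrak K$ are in bijection with $L_+$.*

*Proof.* Let $r$ be a minimal projection of $\mathfrak K$. Then $\mathfrak A'$ acts irreducibly on the finite dimensional space $r\mathcal F$. Two minimal projections give equivalent representations of $\mathfrak A'$ exactly when they lie in the same minimal ideal. We show that the representations which occur are the $\sigma_1'\otimes\sigma_2'$ with $(\sigma_1,\sigma_2)\in L_+$.

*Step 1: $r\mathcal F$ is of the form $\sigma_1'\otimes\sigma_2'$, with $\operatorname{wt}(\sigma_1)+\operatorname{wt}(\sigma_2)>1$.* If $N_\iota'=\mathbb C$ for some $\iota$, this is clear, because the GNS representation of $A_\iota$ is then irreducible and has weight $1$. So assume that neither commutant is $\mathbb C$.

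Then $R_\iota$ is injective on $r\mathcal F$. Indeed, suppose $R_\iota\zeta=0$ with $\zeta\in r\mathcal F$. Choose $y_j\in(N_j')^\circ$ with $\|y_j\xi_j\|=1$. The vectors
$$(\rho_\iota(y_\iota)\rho_{\bar\iota}(y_{\bar\iota}))^n\zeta=\zeta\otimes(y_{\bar\iota}\xi_{\bar\iota}\otimes y_\iota\xi_\iota)^{\otimes n}$$
lie in the finite dimensional space $r\mathcal F$, have norm $\|\zeta\|$, and tend weakly to $0$. So $\zeta=0$.

Take Bessel families $E_\iota$ in $(N_\iota')^\circ$. Let $w$ run through the products $\rho_1(c_1)\rho_2(d_1)\cdots\rho_1(c_n)\rho_2(d_n)$ with $c_j\in E_1$ and $d_j\in E_2$. For $\zeta\in r\mathcal F$, the right-handed form of (2) gives
$$\sum_w\|w\zeta\|^2\le C\sum_w\|R_1w\zeta\|^2\le C\|\Pi_{2n}\zeta\|^2\to0.\tag{8}$$
Take $E_1=\{u_p\}$ and $E_2=\{u_q\}$, for nontrivial projections $p\in N_1'$ and $q\in N_2'$. Then (3) and (8) show that the two right actions commute on $r\mathcal F$. So this space is of the form $\sigma_1'\otimes\sigma_2'$. Taking the extremal families of Lemma 2.1(ii) in (8), and using (4), gives the strict inequality.

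*Step 2: each $\sigma_\iota$ is isolated.* Suppose not, and let $K\subseteq H_\iota$ be any copy of $\sigma_\iota$. Glimm's lemma gives an isometric $A_\iota$-intertwiner $Y:K\to H_\iota^{\mathcal U}\ominus H_\iota$, where $H_\iota^{\mathcal U}$ is a Hilbert space ultrapower.

On $\mathcal F=R_\iota\mathcal F\otimes H_\iota$, the algebra $A_{\bar\iota}$ acts on the first factor. The algebra $A_\iota$ acts on the second factor of $\Omega\otimes H_\iota$, and on the first factor of its orthogonal complement. Hence $R_\iota\mathcal F\otimes K$ is invariant under $\mathfrak A$, and $1\otimes Y$ is an isometric $\mathfrak A$-intertwiner from it into $\mathcal F^{\mathcal U}\ominus\mathcal F$.

Compact operators vanish on $\mathcal F^{\mathcal U}\ominus\mathcal F$, so $r$ vanishes on $R_\iota\mathcal F\otimes K$. As $K$ was arbitrary, $r\rho_\iota(z_{\sigma_\iota})=0$. This contradicts Step 1.

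*Step 3: every $(\sigma_1,\sigma_2)\in L_+$ occurs.* Put $\alpha_\iota=\operatorname{wt}(\sigma_\iota)$. Since $\sigma_\iota$ is isolated, $A_\iota$ contains the ideal $\mathcal K(K_{\sigma_\iota})\otimes1$, acting on $z_{\sigma_\iota}H_\iota$. Let $s_\iota$ be the support projection of $D_{\sigma_\iota}$ in this ideal, and let $B_\iota=s_\iota A_\iota s_\iota+\mathbb C1$.

Lemma 2.1 applies to $B_\iota$, with $z=s_\iota$ and $\alpha=\alpha_\iota$. Counting dimensions gives $s_\iota B_\iota\xi_\iota=s_\iota H_\iota$. So the basis in Lemma 2.1(i) satisfies
$$\sum b_{jk}^*Q_\iota b_{jk}=s_\iota.\tag{9}$$
By symmetry assume $\alpha_1>1/2$. Then $D_{\sigma_1}$ has rank one, and (9) for $\iota=1$ reads $s_1Q_1s_1=\alpha_1s_1$. With $(b_{jk})$ now the basis for $\iota=2$, put
$$y=1-s_2+\sum b_{jk}^*(1-s_1)b_{jk}.$$
In any representation, $\ker y$ is the largest $B_2$-invariant subspace on which $s_1=s_2=1$.

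Suppose this kernel is nonzero in some representation of the Calkin algebra of $\mathcal F$, where $Q_1+Q_2=1$. The compression of $Q_1$ to the kernel is $\alpha_1$, so that of $Q_2$ is $1-\alpha_1$. Compressing (9) for $\iota=2$ gives $(1-\alpha_1)/\alpha_2=1$, a contradiction. Thus $y$ is invertible modulo compact operators. Hence its kernel projection $r_0$ on $\mathcal F$ belongs to $\mathfrak K$.

Apply Lemma 4.2(ii) to $B_1$ and $B_2$, with the representations given by Lemma 2.1. The range of $V$ lies in $r_0\mathcal F$. For $a\in\mathcal B$ we have $\rho_\iota(z_{\sigma_\iota})a\Omega=as_\iota\Omega$. Since $\pi(s_\iota)=1$, the formula for $V$ gives $\rho_\iota(z_{\sigma_\iota})V=V$ for both $\iota$. So some minimal projection $r\le r_0$ has $r\rho_1(z_{\sigma_1})\rho_2(z_{\sigma_2})\ne0$. By Step 1, its pair is $(\sigma_1,\sigma_2)$. ∎

*Proof of Theorem 2(iv).* Suppose the states are faithful. For isolated $\sigma$, the operator $D_\sigma$ is then injective and of finite rank, so $\sigma$ is an atom. Hence $L_+\subseteq L$.

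In Step 3 the projections $s_\iota=z_{\sigma_\iota}$ are now central in $A_\iota$. Therefore $r_0\mathcal F$ is invariant under $\mathfrak A$ and carries a multiple of $\sigma_1\otimes\sigma_2$. So $r_0$ is central, and the minimal ideal attached to the pair is $r_0\mathfrak A\cong B(K_{\sigma_1}\otimes K_{\sigma_2})$. By (ii), $r_0\mathfrak J=0$. This gives the decomposition. It also gives $\mathfrak J\cap\mathfrak K=0$, so $\mathfrak J$ is simple by (i).

If $L=L_+$, then $\mathfrak J=\mathfrak A_0$ is unital. Conversely, if $\mathfrak J$ has a unit $p$, then $(1-p)\mathcal F=(1-p)\mathfrak A\Omega$ is finite dimensional. So $1-p\in\mathfrak K$ and $L=L_+$. ∎

## §6. Creation operators and pure infiniteness.

For a reduced word $m$ that begins and ends with $2$, define
$$X_n(m)=\lambda^{-n/2}\Phi^n(m)\in\mathfrak A,\qquad Y_n(m)=\lambda^{-n/2}\Phi^n(mP_1)\in B(\mathcal F).$$
Since $P_1mP_1=0$, we have $m=mP_1+P_1m+Q_1mQ_1$. Hence, by (5),
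$$\|X_n(m)-Y_n(m)-Y_n(m^*)^*\|\le\lambda^{-n/2}\|m\|.\tag{10}$$
By (a),
$$Y_n(m)\eta=\lambda^{-n/2}\sum_{w\in W_n}\widehat{w^*}\otimes\hat m\otimes P_1w\eta.\tag{11}$$
So, for two such words $m$ and $m'$ of the same length,
$$Y_n(m')^*Y_n(m)=\langle\hat m,\hat m'\rangle\,\lambda^{-n}\Phi^n(P_1)\longrightarrow\langle\hat m,\hat m'\rangle\,h.\tag{12}$$
We write $\precsim$ for Cuntz subequivalence.

**Proposition 6.1.** *If $\phi_1$ and $\phi_2$ are not both traces, then $h\oplus h\precsim a$ for every noncompact positive $a\in\mathfrak A$.*

*Proof.* By Lemma 3.1, choose $x$ with $Q_1x^*axQ_1\ge Q_1$. Choose $a_\iota\in A_\iota^\circ$ with $\|a_\iota^*\xi_\iota\|\le\|a_\iota\xi_\iota\|=1$, the inequality being strict for at least one $\iota$. Put
$$m_1=fa_1(a_2a_1)^kf,\qquad m_2=ga_1(a_2a_1)^kf.$$
Then $\hat m_1$ and $\hat m_2$ are orthonormal, while $\|\widehat{m_j^*}\|\to0$ as $k\to\infty$.

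Form the rows $X=(X_n(m_1),X_n(m_2))$ and $Y=(Y_n(m_1),Y_n(m_2))$. Take $k$ large and then $n$ large. By (10) and (12), this makes $\|X-Y\|$ and $\|Y^*Y-h\oplus h\|$ as small as we wish. By (11), $Y=Q_1Y$, so $Y^*x^*axY\ge Y^*Y$.

Thus for every $\epsilon>0$ we can arrange that $X^*x^*axX\ge h\oplus h-\epsilon$. This implies $(h\oplus h-\epsilon)_+\precsim a$. ∎

*Proof of Theorem 3(i).* Taking $a=h$ shows that $h$ is properly infinite. Hence every positive $b$ in the ideal $\mathfrak J$ generated by $h$ satisfies $b\precsim h$ [KR, Proposition 3.5]. So $b\oplus b\precsim a$ for all positive $a,b\in\mathfrak J$ with $a\notin\mathfrak K$. The simple algebra $\mathfrak J/(\mathfrak J\cap\mathfrak K)$ is therefore purely infinite. ∎

## §7. Traces.

In this section $\phi_1$ and $\phi_2$ are traces. Then $\phi$ is a trace. All three states are faithful, since their GNS representations are. So $\mathfrak J$ is simple. The letters $e,f,g$ are self-adjoint, and $E_0=\{f,g\}$. Write $\phi_d=\operatorname{Tr}\otimes\phi$ on $M_d(\mathfrak A)$.

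The following lemma supplies approximate circular systems. It does not require $\mathfrak J$ to contain any projection.

**Lemma 7.1.** *Let $k,k'\in M_d(\mathfrak J)$ be positive, let $F\subseteq M_d(\mathfrak A)$ be finite, and let $r\in\mathbb N$ and $\epsilon>0$. There are $c_1,\dots,c_r\in M_d(\mathfrak J)$ and $S_i,T_i\in M_d(B(\mathcal F))$ such that the following hold to within $\epsilon$ in norm, for all $a\in F$ and all $i,j$:*
$$c_i\approx S_i+T_i^*,\qquad S_i^*aS_j\approx\delta_{ij}\phi_d(ak')k,\qquad T_i^*aT_j\approx\delta_{ij}\phi_d(ak)k',$$
$$S_i^*aT_j\approx0,\qquad T_i^*aS_j\approx0.$$

*Proof.* We may assume $1\in F$. The relations then bound the norms of $S_i$ and $T_i$, so we are free to perturb $F$, $k$ and $k'$.

First let $d=1$ and $k=k'=h$, and ask only that $c_i\in\mathfrak A$. Assume $F$ lies in the span of $1$ and the reduced words of length at most $N$. Choose $l>N$ with $h_l$ close to $h$. To each triple $(i,s,t)$, with $i\le r$ and $s,t\in W_l$, assign a word
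$$m(i,s,t)=(fe)^Nge\,\mu(i,s,t)\,eg(ef)^N.$$
Here the $\mu(i,s,t)$ are distinct reduced words in $e,f,g$, all of one length, with first letter $f$ and last letter $g$. The words $m(i,s,t)$ and their adjoints are all distinct and give orthonormal vectors. Each of them starts with $(fe)^Ng$.

For two words $m,m'$ in this collection, $s,s'\in W_l$ and $a\in F$, we claim that
$$Y_n(m')^*\,s'as^*\,Y_n(m)=\delta_{mm'}\,\phi(s'as^*)\,\lambda^{-n}\Phi^n(P_1).\tag{13}$$
Indeed, by (11), (a) and (b),
$$as^*Y_n(m)\eta=\lambda^{-n/2}\sum_{w\in W_n}a\widehat{s^*}\otimes\widehat{w^*}\otimes\hat m\otimes P_1w\eta.$$
The vector $a\widehat{s^*}$ is a sum of tensors ending with $1$ whose lengths are within $N$ of $2l$. Those of length different from $2l$ contribute nothing to the inner product with $s'^*Y_n(m')\eta'$. For an odd difference, the first indices differ. For an even difference, the first $g$ in one of $m,m'$ meets an $f$ in the other. The tensors of length $2l$ give (13).

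Now put
$$c_i=\lambda^{-l}\sum_{s,t}s^*X_n(m(i,s,t))\,t,$$
$$S_i=\lambda^{-l}\sum_{s,t}s^*Y_n(m(i,s,t))\,t,\qquad T_i=\lambda^{-l}\sum_{s,t}t^*Y_n(m(i,s,t)^*)\,s.$$
By (10), $c_i-S_i-T_i^*\to0$ as $n\to\infty$. By (13), the mixed products vanish, and by the trace property
$$S_i^*aS_j=T_i^*aT_j=\delta_{ij}\,\phi(ah_l)\,\lambda^{-n-l}\Phi^{n+l}(P_1)\longrightarrow\delta_{ij}\,\phi(ah_l)\,h.$$
This proves the special case.

In general, since $h$ is full in $\mathfrak J$, we may assume that $k=\sum_pb_p^*hb_p$ and $k'=\sum_qb_q'^*hb'_q$. These are finite sums, with rows $b_p,b_q'\in M_{1,d}(\mathfrak J)$. Apply the special case with a small tolerance, with index set $\{(i,p,q)\}$, and with the finite set of all $ba\tilde b^*$, where $a\in F$ and $b,\tilde b$ are among these rows. Then take
$$c_i=\sum_{p,q}b_q'^*c_{ipq}b_p,\qquad S_i=\sum_{p,q}b_q'^*S_{ipq}b_p,\qquad T_i=\sum_{p,q}b_p^*T_{ipq}b'_q.$$
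For example, $S_i^*aS_i\approx\sum_{p,q}\phi(b_q'ab_q'^*h)\,b_p^*hb_p=\phi_d(ak')k$. The other relations follow in the same way. ∎

For positive $a\in M_d(\mathfrak J)$, let $d_\phi(a)=\lim_n\phi_d(a^{1/n})$.

**Proposition 7.2.** *The normalization of $\phi|_{\mathfrak J}$ is the only tracial state on $\mathfrak J$. If $a,b\in M_d(\mathfrak J)$ are positive and $d_\phi(a)<d_\phi(b)$, then $a\precsim b$.*

*Proof.* Take $d=1$, $F=\{1\}$ and $\epsilon=1/r$ in Lemma 7.1. The rows $(S_1,\dots,S_r)$ and $(T_1,\dots,T_r)$ have norms bounded independently of $r$. The corresponding columns have norms $O(\sqrt r)$. Hence
$$\frac1r\sum c_i^*c_i=\phi(k')k+O(r^{-1/2}),\qquad\frac1r\sum c_ic_i^*=\phi(k)k'+O(r^{-1/2}).$$
Every tracial state $\tau$ on $\mathfrak J$ therefore satisfies $\phi(k')\tau(k)=\phi(k)\tau(k')$. This proves uniqueness.

For comparison, fix $\delta>0$ and let $a_0=(a-\delta)_+$. Choose positive contractions $k\in C^*(a)$ and $k'\in C^*(b)$ with $ka_0=a_0$ and
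$$\phi_d(k)\le d_\phi(a)<\phi_d(k'^3).$$
Apply Lemma 7.1 with $r=1$ and $F=\{1,k'^2\}$. For $\eta$ in the range of $a_0$ we have $k\eta=\eta$, so
$$\|k'c_1\eta\|\ge\Big(\sqrt{\phi_d(k'^3)-\epsilon}-\sqrt{\phi_d(k)+\epsilon}-\epsilon\Big)\|\eta\|.$$
For small $\epsilon$ the constant is positive. Then $a_0c_1^*k'^2c_1a_0$ dominates a positive multiple of $a_0^2$. Hence $a_0\precsim k'\precsim b$. ∎

**Proposition 7.3.** *The stable rank of $\mathfrak A$ is 1.*

*Proof.* An extension of a finite dimensional C\*-algebra by an ideal of stable rank 1 has stable rank 1 (Rieffel [Ri]; see [D2, Proposition 2.4]). So it suffices to show that the invertibles are dense in $\mathfrak J^+=\mathfrak J+\mathbb C1$.

Suppose they are not. By Rørdam's theorem [Rø, 2.6], there is $y=\mu+y_0$, with $\mu\in\mathbb C$ and $y_0\in\mathfrak J$, such that
$$\|y\|=\operatorname{dist}(y,\operatorname{GL}(\mathfrak J^+))=1.$$
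Let $\gamma=\|\phi|_{\mathfrak J}\|$, and let $\tau$ be the tracial state of $\mathfrak J^+$ extending $\gamma^{-1}\phi|_{\mathfrak J}$. Then $\theta=\tau(y^*y)<1$. Otherwise $1-y^*y$ and $1-yy^*$ would annihilate $\mathfrak J$. This would make $y$ unitary, or the direct sum of a unitary and a scalar, and so a limit of invertibles.

Choose positive contractions $k_n\in\mathfrak J$ with $k_ny_0\to y_0$, $y_0k_n\to y_0$ and $\tau(k_n)\to1$. Apply Lemma 7.1 with $k=k'=k_n$, $r=2$, $\epsilon=1/n$ and $F=\{1,y,y^*y,yy^*,(1-k_n)^2\}$. For $j=1,2$ put
$$\ell_{j,n}=\frac{S_j+T_j}{\sqrt{2\gamma}},\qquad x_{j,n}=\frac{c_j+c_j^*}{\sqrt{2\gamma}}\in\mathfrak J.$$
Let $k,\ell_j,x_j$ be the classes of these sequences in $\ell^\infty(B(\mathcal F))/c_0(B(\mathcal F))$. We represent this algebra in its universal representation. Then
$$x_j=\ell_j+\ell_j^*,\qquad k\ell_j=\ell_j,\qquad ky_0=y_0k=y_0,\qquad\ell_j^*a\ell_{j'}=\delta_{jj'}\tau(a)k,$$
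the last for $a\in\{1,y,y^*y,yy^*\}$.

Let $p_j$ be the range projection of $\ell_j$, and let $q$ be the spectral projection of $k$ for $[0,1)$. Then $p_1,p_2,q$ are mutually orthogonal, and
$$qy=yq=\mu q,\qquad p_1yp_2=0,\qquad\|p_1y\|^2\le\theta,\qquad\|p_2y^*\|^2\le\theta.\tag{14}$$

For $\eta$ orthogonal to the range of $\ell_j$, we have
$$x_j\eta=\ell_j\eta,\qquad x_j\ell_j\eta=\ell_j^2\eta+k\eta,\qquad x_j\ell_j^n\eta=\ell_j^{n+1}\eta+\ell_j^{n-1}\eta\quad(n\ge2).$$
Hence $p_j^\perp x_j^np_j^\perp=\nu_n(k)p_j^\perp$. Here $\nu_n(s)$ is the sum, over Dyck paths of length $n$, of $s$ raised to the number of returns to height zero.

The function $G(s)=\sum_n(it)^n\nu_n(s)/n!$ is continuous on $[0,1]$, and it is real because $\nu_n=0$ for odd $n$. Its value $G(1)=J_1(2t)/t$ is the Fourier transform of the semicircle law. Fix $t>0$ with $G(1)=0$. Then $G(k)=G(k)q$, and $u_j=e^{itx_j}$ satisfies $p_j^\perp u_jp_j^\perp=G(k)$.

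Put $U=\zeta u_1u_2$, where $\zeta=-\mu$ if $|\mu|=1$ and $\zeta=1$ otherwise. We have $u_2p_2^\perp=G(k)+p_2u_2p_2^\perp$, and this operator has range orthogonal to $p_1$. Since $G(k)p_2=0$, it follows that
$$p_1^\perp Up_2^\perp=\zeta G(k)^2.\tag{15}$$

The element $U$ is the class of a sequence of unitaries $U_n\in\mathfrak J^+$. Each contraction $U_n^*y$ has distance $1$ from the invertibles, so its spectrum is the closed unit disc. The boundary point $1$ is an approximate eigenvalue. Hence $(U_n-y)^*(U_n-y)$ is not invertible for any $n$, and so neither is $(U-y)^*(U-y)$. There is therefore a unit vector $\xi$ with $U\xi=y\xi$. Put $\xi'=y\xi$. Since $\|\xi'\|=1$, we also have $y^*\xi'=\xi$.

Let $r_j=1-p_j-q$. By (15), $Ur_2=p_1Ur_2$ and $r_1U=r_1Up_2$. Together with (14), this gives
$$\|r_2\xi\|=\|r_2U^*\xi'\|\le\|p_1\xi'\|=\|p_1yr_2\xi\|\le\sqrt\theta\,\|r_2\xi\|,$$
$$\|r_1\xi'\|=\|r_1U\xi\|\le\|p_2\xi\|=\|p_2y^*r_1\xi'\|\le\sqrt\theta\,\|r_1\xi'\|.$$
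Hence $r_2\xi=p_2\xi=0$, that is, $\xi=q\xi$. Then $U\xi=y\xi=\mu\xi$, so $|\mu|=1$. Now (15) gives
$$\mu=\langle U\xi,\xi\rangle=-\mu\|G(k)\xi\|^2,$$
which is impossible. ∎

Propositions 7.2 and 7.3 prove Theorem 3(ii).

## §8. Simplicity and the conjectures.

*Proof of Theorem 1.* Suppose first that $\dim H_1=\dim H_2=2$. Each $A_\iota$ is then $\mathbb C^2$, or $M_2(\mathbb C)$ with a pure state. If both are $\mathbb C^2$, then $L\ne\emptyset$ and Lemma 4.2 gives a character of $\mathfrak A$. Otherwise $L_+\ne\emptyset$ and $\mathfrak K\neq0$ by Proposition 5.1. So the first two conditions both fail. In all other cases their equivalence follows from Theorem 2. For faithful states $L_+\subseteq L$, which gives the final assertion.

Selfless algebras are simple [R1, Theorem 3.1]. Conversely, suppose $\mathfrak A$ is simple, so that $\mathfrak J=\mathfrak A$ and $\mathfrak K=0$. If $\phi$ is not a trace, then $\mathfrak A$ is purely infinite by Theorem 3(i). A simple purely infinite algebra is selfless with respect to every state [O2, Theorem 3].

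If $\phi$ is a trace, we follow Ozawa's argument. (One could instead combine Proposition 7.2 with [R2, Theorem 1.1].) Apply Lemma 7.1 with $k=k'=1$, along a cofinal ultrafilter $\mathcal U$ on the pairs $(F,\epsilon)$. This gives an isometry $\ell=(S_1+T_1)/\sqrt2$ in $B(\mathcal F)^{\mathcal U}$ with
$$\ell^*a\ell=\phi(a)1\quad(a\in\mathfrak A),\qquad\ell+\ell^*\in\mathfrak A^{\mathcal U}.$$
The universal C\*-algebra generated by $\mathfrak A$ and an isometry satisfying the first relation is the reduced free product of $\mathfrak A$ with the Toeplitz algebra in its vacuum state ([Pi]; see [BO, §§4.6–4.7]).

Restricting to the subalgebra generated by $\mathfrak A$ and $\ell+\ell^*$ gives a unital $*$-homomorphism $\mathfrak A*C([-2,2])\to\mathfrak A^{\mathcal U}$ that extends the diagonal embedding. Here $[-2,2]$ carries the semicircle law. That law has no atoms, so the domain is simple with a unique tracial state, by Theorems 2 and 3. The homomorphism is therefore injective and state preserving. ∎

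The next two corollaries are Conjectures 7.1 and 7.3 of [D2].

**Corollary 8.1.** *Let $X$ and $Y$ be compact Hausdorff spaces, each with more than one point, carrying Radon probability measures $\mu$ and $\nu$ of full support. Then $(C(X),\mu)*(C(Y),\nu)$ is simple if and only if $\mu(\{x\})+\nu(\{y\})<1$ for all $x\in X$ and $y\in Y$.*

*Proof.* The weight of a point is its mass, so this is Theorem 1. ∎

**Corollary 8.2.** *Let $A_1$ and $A_2$ be finite dimensional, with faithful states. Then $\mathfrak A$ is simple if and only if*
$$\frac1{1-\alpha}<\sum_{i=1}^m\frac1{\beta_i}$$
*whenever $\alpha$ is the mass of a one-dimensional summand of one algebra and $\beta_1,\dots,\beta_m$ are the eigenvalues of the density matrix on a simple summand of the other.*

*Proof.* An atom of dimension at least two has weight at most $1/4$, by Lemma 2.1. So only pairs containing a character can belong to $L$. For these pairs the stated inequality is the condition of Theorem 1. ∎

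The last corollary contains the stable rank conjecture of [D2], the conjecture of Choda and Dykema, and the answer to the question in [KE].

**Corollary 8.3.** *Consider the reduced free product of any family of at least two unital C\*-algebras different from $\mathbb C$, with respect to states whose GNS representations are faithful.*

*(i) If all the states are traces, it has stable rank 1.*

*(ii) If some state is not a trace and the free product is simple, it is purely infinite.*

*(iii) It is simple if and only if it is selfless.*

*Proof.* By associativity we may assume there are two factors. Everything then follows from Theorems 1 and 3, except (i) for $\mathbb C^2*\mathbb C^2$. By [D2, Proposition 2.7], that algebra has an ideal $C_0(I,M_2(\mathbb C))$, with $I$ an open interval, whose quotient is finite dimensional. So it too has stable rank 1. ∎

## References

[Av] D. Avitzour, *Free products of C\*-algebras*, Trans. Amer. Math. Soc. 271 (1982).

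[BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, Amer. Math. Soc., 2008.

[CD] M. Choda, K. Dykema, *Purely infinite, simple C\*-algebras arising from free product constructions, III*, arXiv:math/9911008.

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. 387 (1988).

[Di] J. Dixmier, *C\*-algebras*, North-Holland, 1977.

[D1] K. Dykema, *Free products of finite dimensional and other von Neumann algebras with respect to non-tracial states*, Fields Inst. Commun. 12 (1997).

[D2] K. Dykema, *Simplicity and the stable rank of some free product C\*-algebras*, Trans. Amer. Math. Soc. 351 (1999). Numbering follows arXiv:funct-an/9702015.

[D3] K. Dykema, *Purely infinite, simple C\*-algebras arising from free product constructions, II*, Math. Scand. 90 (2002).

[DHR] K. Dykema, U. Haagerup, M. Rørdam, *The stable rank of some free product C\*-algebras*, Duke Math. J. 90 (1997).

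[DR1] K. Dykema, M. Rørdam, *Purely infinite simple C\*-algebras arising from free product constructions*, arXiv:funct-an/9601004.

[DR2] K. Dykema, M. Rørdam, *Projections in free product C\*-algebras*, Geom. Funct. Anal. 8 (1998).

[FKOP] F. Flores, M. Klisse, M. Ó Cobhthaigh, M. Pagliero, *Selfless reduced free products and graph products of C\*-algebras*, arXiv:2510.24675.

[G] M. Gould, *The selfless dichotomy*, arXiv:2606.09654.

[H] K. Hasegawa, *Bass–Serre trees of amalgamated free product C\*-algebras*, Int. Math. Res. Not. (2019).

[HKR] B. Hayes, S. Kunnawalkam Elayavalli, L. Robert, *Selfless reduced free product C\*-algebras*, arXiv:2505.13265.

[I] N. Ivanov, *Reduced free products of finite dimensional C\*-algebras*, arXiv:math/0610713.

[K] M. Klisse, *Simplicity of right-angled Hecke C\*-algebras*, Int. Math. Res. Not. (2023).

[KE] S. Kunnawalkam Elayavalli, *On a selfless path*, arXiv:2611.39904.

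[KP] M. Klisse, M. Pagliero, *A new characterisation of selflessness*, arXiv:2610.32395.

[KR] E. Kirchberg, M. Rørdam, *Non-simple purely infinite C\*-algebras*, Amer. J. Math. 122 (2000).

[O1] N. Ozawa, *A Kurosh type theorem for type II$_1$ factors*, Int. Math. Res. Not. (2006).

[O2] N. Ozawa, *Proximality and selflessness for group C\*-algebras*, preprint, 2025.

[Pi] M. Pimsner, *A class of C\*-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$*, Fields Inst. Commun. 12 (1997).

[Po] R. Powers, *Simplicity of the C\*-algebra associated with the free group on two generators*, Duke Math. J. 42 (1975).

[R1] L. Robert, *Selfless C\*-algebras*, Adv. Math. (2025).

[R2] L. Robert, *Strict comparison and selflessness*, arXiv:2609.15776.

[Ri] M. Rieffel, *Dimension and stable rank in the K-theory of C\*-algebras*, Proc. London Math. Soc. 46 (1983).

[Rø] M. Rørdam, *Advances in the theory of unitary rank and regular approximation*, Ann. of Math. 128 (1988).

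[T] H. Thiel, *Diffuse traces and Haar unitaries*, arXiv:2009.06940.

[U] Y. Ueda, *Factoriality, type classification and fullness for free product von Neumann algebras*, Adv. Math. 228 (2011).

[V] D. Voiculescu, *Symmetries of some reduced free product C\*-algebras*, Lecture Notes in Math. 1132, Springer, 1985.

[VDN] D. Voiculescu, K. Dykema, A. Nica, *Free random variables*, CRM Monograph Series 1, Amer. Math. Soc., 1992.
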